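\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\dC}{\mathbb{C}}\newcommand{\dR}{\mathbb{R}}
\newcommand{\dE}{\mathbb{E}}\newcommand{\dP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\ind}{\mathbf{1}}\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\weak}{\rightsquigarrow}\newcommand{\HS}{\mathrm{HS}}
\numberwithin{equation}{section}

\title{Spectrum of non-Hermitian L\'evy--Khintchine random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_n$ be an $n\times n$ matrix with i.i.d.\ complex entries whose law may depend on $n$. Suppose that the squared norm of a centered row converges in law, and that the large entries have a logarithmic moment of order $p>1$. We prove that the empirical distribution of the eigenvalues converges in probability to a deterministic measure, which depends only on the limiting law of the norm. We assume no density, no regularity of the tail and no restriction on the sparsity. The circular law, its sparse and heavy tailed versions, and the limit law for Bernoulli$(d/n)$ entries are special cases. For a fixed entry law in the domain of attraction of an $\alpha$-stable law, $0<\alpha\leq2$, the convergence is almost sure. This removes both additional hypotheses from the theorem of Bordenave, Caputo and Chafa\"i, and extends the circular law to the whole Gaussian domain of attraction.
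\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

To an $n\times n$ complex matrix $B$, with eigenvalues $\lambda_1(B),\ldots,\lambda_n(B)$ and singular values $s_1(B)\geq\cdots\geq s_n(B)$, we attach the probability measures
\[
\mu_B=\frac1n\sum_{k=1}^n\delta_{\lambda_k(B)}
\quad\text{and}\quad
\nu_B=\frac1n\sum_{k=1}^n\delta_{s_k(B)}.
\]
Let $X$ be the top left $n\times n$ corner of an infinite array $(X_{ij})$ of i.i.d.\ complex random variables. If they have variance one, then almost surely (a.s.) $\mu_{X/\sqrt n}$ tends to the uniform law on the unit disc. This is the circular law, proved in this generality by Tao and Vu \cite{TV} after the work of Girko \cite{Girko}, Bai \cite{Bai} and many others, see \cite{BC}. Bai and Hu \cite{BH} consider a version under Lindeberg's condition.

Other limits appear when a few entries carry a positive part of the norm of a row. Bordenave, Caputo and Chafa\"i \cite{BCC} work under three hypotheses:
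\begin{enumerate}
\item[(H1)] $t^\alpha\dP(|X_{11}|\geq t)$ is slowly varying for some $\alpha\in(0,2)$, and the phase of $X_{11}$ given $|X_{11}|\geq t$ converges in law as $t\to\infty$;
\item[(H2)] $t^\alpha\dP(|X_{11}|\geq t)$ has a finite positive limit;
\item[(H3)] $X_{11}$ has a bounded density on $\dR$ or on $\dC$.
\end{enumerate}
Their main theorem states that if $n\dP(|X_{11}|\geq a_n)\to1$, then $\mu_{X/a_n}$ tends a.s.\ to a measure $\mu_\alpha$ which depends only on $\alpha$. They point out that the methods of \cite{RV} could replace (H3) in their bound on the least singular value. Campbell and O'Rourke \cite{CO} proved such a bound with no moment assumption, and obtained convergence in probability for heavy tailed elliptic matrices. Heiny and Louvaris \cite{HL} treat general slowly varying factors and the case $\alpha=2$ for the model with normalized rows, in probability and under (H3).

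Sparse matrices have been studied separately. The circular law holds in probability as soon as the mean number of nonzero entries in a row tends to infinity, see Rudelson and Tikhomirov \cite{RT} and Sah, Sahasrabudhe and Sawhney \cite{SSS2}. For Bernoulli$(d/n)$ entries, the latter authors \cite{SSS} proved convergence in probability to a limit depending on $d$, and remarked that their proof adapts to light tailed weights. The analogous problem for regular digraphs was solved by He and Huang \cite{HH}. For Hermitian matrices, Jung \cite{Jung} showed that the Gaussian, stable and sparse regimes are instances of a single theorem, indexed by the infinitely divisible laws.

\subsection{Main results}

We prove the non-Hermitian counterpart of this last statement. For each $n$, let $A=A_n$ be an $n\times n$ matrix whose entries are independent copies of $\xi_n=m_n+\zeta_n$, where $m_n\in\dC$ is deterministic and $|m_n|\leq1$. The joint law of the matrices $A_n$ is arbitrary. Our basic hypothesis is the following.
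\begin{enumerate}
\item[(L1)] $\sqrt n\,\dE[\zeta_n;|\zeta_n|\leq1]\to0$, and there exist $\sigma\geq0$ and a measure $\Pi$ on $(0,\infty)$ with $\int(x^2\wedge1)\Pi(dx)<\infty$ such that, for every bounded continuous $f$,
\[
n\,\dE\big[(|\zeta_n|^2\wedge1)f(|\zeta_n|)\big]\longrightarrow\sigma^2f(0)+\int(x^2\wedge1)f(x)\,\Pi(dx).
\]
\end{enumerate}
The first condition fixes the centering. The second is the classical criterion for the convergence in law of the squared norm of a centered row. We shall also refer to two further hypotheses:
\begin{enumerate}
\item[(L2)] $\sup_nn\,\dE[(\ln_+|\zeta_n|)^p]<\infty$ for some $p>1$;
\item[(L3)] for some $\tau\in(0,1)$ and all large $n$, $\dE|\xi_n|^\tau\leq n^{1/\tau}$ and $\dP(|\xi_n-\xi_n'|\geq n^{-1/\tau})\geq\tau$, where $\xi'_n$ is an independent copy of $\xi_n$.
\end{enumerate}
We call $(\sigma,\Pi)$ \emph{supercritical} if $\sigma>0$ or $\Pi((0,\infty))>1$. The symbol $\weak$ stands for weak convergence.

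\begin{thm}[Singular values]\label{th:sv}
Assume (L1). For each $z\in\dC$, there is a probability measure $\nu_{\sigma,\Pi,z}$, determined by $\sigma$, $\Pi$ and $|z|$, such that a.s.\ $\nu_{A-z}\weak\nu_{\sigma,\Pi,z}$.
\end{thm}

\begin{thm}[Eigenvalues]\label{th:main}
Assume (L1--L2). There is an isotropic probability measure $\mu_{\sigma,\Pi}$ on $\dC$, determined by $\sigma$ and $\Pi$, such that in probability
\[
\mu_A\underset{n\to\infty}{\weak}\mu_{\sigma,\Pi}.
\]
If (L3) holds as well, the convergence is almost sure. If $(\sigma,\Pi)$ is supercritical, the limit is characterized by
\begin{equation}\label{eq:brown}
\int\ln|z-w|\,\mu_{\sigma,\Pi}(dw)=\int\ln s\;\nu_{\sigma,\Pi,z}(ds)\quad\text{for a.e.\ }z\in\dC.
\end{equation}
Otherwise $\mu_{\sigma,\Pi}=\delta_0$.
\end{thm}

The pair $(1,0)$ gives the circular law, dense or sparse, and $(0,d\delta_1)$ gives the theorem of \cite{SSS}. Theorem \ref{th:main} also covers sparse matrices with heavy tailed weights, and limits in which a Gaussian part and jumps are both present. For a single array it has the following consequence.

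\begin{thm}[Stable domains of attraction]\label{th:stable}
Let $X_{11}$ be non-constant and let $a_n\to\infty$.
\begin{enumerate}
\item[(i)] If $t^\alpha\dP(|X_{11}|>t)$ is slowly varying, $0<\alpha<2$, and $n\dP(|X_{11}|>a_n)\to1$, then a.s.\ $\mu_{X/a_n}\weak\mu_\alpha$.
\item[(ii)] If $X_{11}$ has a mean $m$, if $V(t)=\dE[|X_{11}-m|^2;|X_{11}-m|\leq t]$ is slowly varying, and $nV(a_n)/a_n^2\to1$, then a.s.\ $\mu_{X/a_n}$ tends to the uniform law on the unit disc.
\end{enumerate}
\end{thm}

Thus the theorem of \cite{BCC} holds without (H2), without (H3), and without the condition on the phase. To our knowledge, almost sure convergence was not known for any discrete entry law of infinite variance. The main step is the following estimate.

\begin{thm}[Small singular values]\label{th:small}
Assume (L1--L2) with $(\sigma,\Pi)$ supercritical, and fix $\gamma\in(1/p,1)$ and $\omega>1$. Let $z$ be uniform on $\Omega=\{\omega^{-1}\leq|z|\leq\omega\}$ and independent of $A$. There is a constant $C$ such that for all $n$ and $1\leq k\leq n/2$,
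\[
\dP\Big(s_{n-k+1}(A-z)\leq e^{-(n/k)^\gamma}\Big)\leq C\big(\ln(n/k)\big)^{-1/4}.
\]
\end{thm}

Theorem \ref{th:sv} is proved in section \ref{se:sv} by the method of moments, in the manner of \cite{Zak}.

Theorem \ref{th:small} is proved in section \ref{se:small}, in three steps. First, approximate null vectors of $A-z$ cannot live on few coordinates. Second, a row of unusually large degree is rarely orthogonal to such a vector. This forces the approximate \emph{left} null vectors to be tiny on most of these rows. Third, if they were, the columns with the same indices would increase a regularized determinant by more than its total size allows. The split between localized and spread vectors goes back to \cite{RV}. The use of rows of large degree and of a generic $z$ comes from \cite{SSS}, and case (b) of lemma \ref{le:pair} is a form of the unique neighbor arguments of \cite{RT,SSS}. Case (a) uses a device from sample compression \cite{BHMZ}. Unlike \cite{SSS}, we do not follow a random walk of singular values: one argument applies to every $k$.

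Theorems \ref{th:main} and \ref{th:stable} are proved in section \ref{se:ev} by Girko's Hermitization. As in \cite{BCC}, the almost sure statement comes from concentration and a polynomial bound on $s_n(A-z)$. We obtain this bound with a summable probability by treating five values of $z$ at once.

Two questions are left open. We do not prove almost sure convergence without (L3), a problem raised in \cite{SSS} for Bernoulli$(d/n)$ entries. We also do not know whether (L2) can be dropped. Some condition of this kind is needed for the integrals in \eqref{eq:brown} to be finite.

\subsection{Notation}

We write $\xi,\zeta$ for $\xi_n,\zeta_n$. The positive constants $c,C$ may change from line to line. They may depend on the sequence of laws and on fixed parameters, but not on $n$ or $k$. The submatrix of $B$ with rows in $I$ and columns in $J$ is $B_{IJ}$, and a bullet stands for all indices. For $\eta>0$ we set
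\[
Q(B,\eta)=(B^*B+\eta^2)^{-1},\qquad N(B,\eta)=\#\{\text{eigenvalues of $B^*B$ in }[0,\eta^2]\}.
\]
Thus $N(B,\eta)$ is the largest dimension of a subspace on which $\|Bv\|\leq\eta\|v\|$. The logarithmic potential of a measure $\mu$ is $U_\mu(z)=\int\ln|z-w|\,\mu(dw)$, so that $U_{\mu_A}(z)=\int\ln s\;\nu_{A-z}(ds)$.

\section{Convergence of the singular values}\label{se:sv}

\subsection{Tightness}

We begin with the only bound on large singular values that we shall need.

\begin{lem}[Tightness]\label{le:tail}
Assume (L1--L2). For $|z|\leq\omega$ and $t\geq1$, we have $\dE\nu_{A-z}((e^t,\infty))\leq Ct^{-p}$. Hence, for $1\leq q<p$,
\[
\dE\int(\ln_+s)^q\,\nu_{A-z}(ds)\leq C\quad\text{and}\quad\dE\int(\ln_+|w|)^q\,\mu_A(dw)\leq C.
\]
\end{lem}

\begin{proof}
We may assume $e^t\geq3\omega$. Write $A=B_1+B_2+B_3$ according to
\[
\xi=\zeta\ind_{|\zeta|\leq e^{t/4}}+\zeta\ind_{|\zeta|>e^{t/4}}+m_n.
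\]
Since $\dE\|B_1\|_\HS^2\leq Cne^{t/2}$, the mean number of singular values of $B_1$ above $e^t/3$ is at most $Cne^{-3t/2}$. The mean rank of $B_2$ is at most $n^2\dP(|\zeta|>e^{t/4})\leq Cnt^{-p}$. The matrix $B_3$ has rank at most one and norm at most $n$, so it has at most $3ne^{-t}$ singular values above $e^t/3$. By lemma \ref{le:basic}(i), the number of singular values of $A-z$ above $e^t$ is at most the sum of these three counts. The bound on $\mu_A$ follows from lemma \ref{le:basic}(ii).
\end{proof}

\subsection{Proof of theorem \ref{th:sv}}

Take $K$ with $\Pi(\{K\})=0$, and let $B$ be obtained from $A$ by replacing each entry by $\zeta\ind_{|\zeta|\leq K}-\dE[\zeta;|\zeta|\leq K]$. By (L1), the subtracted mean is $o(n^{-1/2})$. Hence $\dE|B_{11}|^l=O(1/n)$ for $l\geq2$, and
\[
n\dE|B_{11}|^{2a}\to c_a:=\sigma^2\ind_{a=1}+\int_0^Kx^{2a}\,\Pi(dx),\qquad a\geq1.
\]
Expand $n^{-1}\dE\tr[((B-z)(B-z)^*)^q]$ into words in $B$ and $B^*$, and the trace of a word into closed walks. Consider the walks of a given shape, with $v$ distinct indices and $u$ distinct entries. They contribute zero if an entry occurs only once, and $O(n^{v-1-u})$ otherwise. Since $v\leq u+1$, only the shapes whose entries form a tree remain in the limit. A closed walk crosses each edge of a tree equally often in both directions. So each entry occurs as often as its conjugate, and the shape contributes a product of numbers $c_a$. The word then contains as many $B$ as $B^*$, and its coefficient is a power of $|z|^2$.

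The moments of $\dE\nu_{B-z}$ therefore converge to limits which depend only on $\sigma,\Pi,K,|z|$. A word of length $l$ has at most $l^l$ shapes, so the limiting moment of order $2q$ is at most $(Cq)^{2q}$. By Carleman's criterion, applied to the symmetrized measures, $\dE\nu_{B-z}$ converges weakly.

Now $\dE\operatorname{rank}(A-B)\leq1+n^2\dP(|\zeta|>K)$. By lemma \ref{le:basic}(i), the distribution functions of $\dE\nu_{A-z}$ and $\dE\nu_{B-z}$ differ by at most $\Pi((K,\infty))+o(1)$. Letting $K\to\infty$, we see that $\dE\nu_{A-z}$ converges to a probability measure which depends only on $\sigma,\Pi,|z|$. Lemma \ref{le:conc} and the Borel--Cantelli lemma conclude the proof. \qed

\section{Small singular values}\label{se:small}

In this section we work under the assumptions of theorem \ref{th:small}, with $M=A-z$ and $T=n/k$. We may assume that $T$, and hence $n$, is larger than any given constant. The symbol $o(\cdot)$ refers to $T\to\infty$. Since $z$ is random, the inequality of arithmetic and geometric means gives, for every $s\times s$ matrix $B$ independent of $z$,
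\begin{equation}\label{eq:det}
\dE|\det(B-z)|^{-1/s}\leq\sup_{w\in\dC}\dE|w-z|^{-1}\leq C.
\end{equation}

\subsection{Effective degree}

We measure the randomness of a row at the scale $e^{-\ell}$ by
\[
d(\ell)=n\min_{w\in\dC}\dE\big[(e^\ell|\xi-w|)^2\wedge1\big].
\]
This function is nondecreasing. Conditioning on an independent copy $\xi'$ gives
\begin{equation}\label{eq:sym}
\dE\big[(e^\ell|\xi-\xi'|)^2\wedge1\big]\geq d(\ell)/n.
\end{equation}

\begin{lem}\label{le:super}
There exist $\ell_*\geq0$ and $d_*>1$ such that $d(\ell_*)\geq d_*$ for all large $n$.
\end{lem}

\begin{proof}
Let $\varphi(x)=(e^{\ell_*}x)^2\wedge1$. By supercriticality, we can choose $\ell_*$, and then $\e<e^{-\ell_*}/2$ with $\Pi(\{\e\})=0$, such that $e^{2\ell_*}\sigma^2+\int_\e^\infty\varphi\,d\Pi>1$. Let $m_n+w_n$ be a minimizer in $d(\ell_*)$. Since $\zeta\to0$ in probability, $w_n\to0$. The event $\{|\zeta|>\e\}$ thus contributes $\int_\e^\infty\varphi\,d\Pi+o(1)$ to $d(\ell_*)$. Its complement contributes
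\[
e^{2\ell_*}n\dE[|\zeta-w_n|^2;|\zeta|\leq\e]\geq e^{2\ell_*}\Big(n\dE[|\zeta|^2;|\zeta|\leq\e]-\frac{n|\dE[\zeta;|\zeta|\leq\e]|^2}{\dP(|\zeta|\leq\e)}\Big),
\]
which is at least $e^{2\ell_*}\sigma^2-o(1)$ by (L1).
\end{proof}

\subsection{Removal of columns}

Fix exponents $1/p<\gamma_0<\gamma_1<\gamma$, and set
\[
R=\lceil\ln^3T\rceil,\qquad r=\lfloor k/(8R)\rfloor,\qquad\Theta=\exp(T^{\gamma_0}/2).
\]
Note that $n/(r+1)\leq8RT$. By lemma \ref{le:tail} and Markov's inequality, the event $\cE_0=\{s_{r+1}(M)\leq\Theta\}$ fails with probability at most $CRT^{1-p\gamma_0}\leq T^{-c}$. The next lemma says that the columns where $Q$ is moderate can be deleted without losing many small singular values.

\begin{lem}[Removal of columns]\label{le:remove}
Suppose that $\cE_0$ holds. Let $B$ be a submatrix of $M$ or $M^*$ with column set $S$. Let $\Gamma\geq1$ and $\eta>0$ satisfy $\eta':=\eta\Gamma\exp(T^{\gamma_0})\leq1$. If $S'\subset S$ and $Q(B,\eta)_{jj}\leq\Gamma^2$ for all $j\in S\setminus S'$, then
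\[
N(B_{\bullet S'},\eta')\geq N(B,\eta)-2r.
\]
\end{lem}

\begin{proof}
Let the columns of $V$ be orthonormal eigenvectors of $B^*B$ for its eigenvalues in $[0,\eta^2]$. Let $P$ be the projection on the coordinates in $S\setminus S'$. From $VV^*\leq2\eta^2Q(B,\eta)$ we get $\|PV\|_\HS^2\leq2\eta^2\Gamma^2n$. Set $\e=\eta\Gamma\sqrt{2n/(r+1)}$, so that $\eta\leq\e$ and $4\Theta\e\leq\eta'$.

On a subspace of codimension at most $r$ we have $\|PVa\|\leq\e\|a\|$. On another one we have $\|BPVa\|\leq\Theta\|PVa\|$. For $a$ in both, the vector $v=(I-P)Va$ is supported in $S'$ and satisfies $\|v\|\geq\|a\|/2$. Moreover $\|Bv\|\leq(\eta+\Theta\e)\|a\|\leq4\Theta\e\|v\|$.
\end{proof}

\subsection{Delocalization}

The aim of this paragraph is the following statement.

\begin{prop}[No localized null space]\label{pr:loc}
There is a constant $\rho\in(0,1/16)$ such that, with probability at least $1-T^{-c}$,
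\[
N\big(M_{\bullet S},\exp(-T^{\gamma_1})\big)<k/2\quad\text{for all $S$ with }|S|\leq\rho n.
\]
\end{prop}

We first select a scale. Let $c_*=d_*-1-\ln d_*>0$ and $\kappa=\min(1,c_*/4)$. Let $K$ be a large absolute constant, and let $\rho$ be small in terms of $K$ and $\kappa$. Put $\ell_i=T^{\gamma_0}(12R)^i$. Since $d$ is nondecreasing, there is $i\leq\lceil K/\kappa\rceil$ such that one of the following holds:
\begin{enumerate}
\item[(a)] $d(\ell_i)\geq K$;
\item[(b)] $d_*\leq d(\ell_i)<K$ and $d(\ell_{i+1})\leq d(\ell_i)+\kappa$.
\end{enumerate}
For this $i$ we write $\underline\ell=\ell_i$ and $\bar\ell=\ell_{i+1}$, and we set
\[
\ell=4\underline\ell,\qquad\eta_0=e^{-3R\ell}=e^{-\bar\ell}\geq\exp(-T^{\gamma_1}),\qquad\e_T=\ln(4T)/R.
\]
For $S'\subset S$, let $\cF(S,S')$ be the event that $Q(M_{\bullet S},\eta_0)_{jj}>e^{2\ell}$ for all $j\in S'$.

\begin{lem}\label{le:pair}
If $|S|=s$ with $\max(k/4,\ln T)\leq s\leq\rho n$, and $|S'|\geq(1-\e_T)s$, then
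\[
\dP(\cF(S,S'))\leq\Big(\frac s{en}\Big)^se^{-cs}.
\]
\end{lem}

\begin{proof}
We condition on $z$. Let $x_i=A_{iS}$ and $Q=Q(M_{\bullet S},\eta_0)$. Suppose that $\cF=\cF(S,S')$ holds. For $j\in S'$, the vector $v=Qe_j/\sqrt{Q_{jj}}$ satisfies $v^*Q^{-1}v=1$ and $|v_j|\geq e^\ell$. In particular $\|v\|\leq1/\eta_0$ and $\|M_{\bullet S}v\|\leq1$. Since $|z|\geq1/\omega$,
\begin{equation}\label{eq:see}
|x_iv|\leq1\ \text{ for all }i\notin S,\qquad|x_jv|\geq e^\ell/\omega-1\geq4.
\end{equation}
We shall also use that $(s/n)^{|S'|}\leq(s/n)^s(4T)^{\e_Ts}=(s/n)^se^{o(s)}$.

\emph{Case (a).} Fix $4s$ disjoint blocks of rows outside $S$, each of size at least $n/(8s)$. For a block $b$ set $G_b=\sum_{i\in b}x_i^*x_i$. For a family $\cB$ of $2s$ blocks set $W=\eta_0^2+\sum_{b\in\cB}G_b$, and choose $\cB$ so as to maximize $\det W$. Since $\sum_{b\in\cB}\tr(W^{-1}G_b)\leq s$, some $b_0\in\cB$ has $\tr(W^{-1}G_{b_0})\leq1/2$. Then $\det(W-G_{b_0})\geq\frac12\det W$. For $b\notin\cB$, maximality gives
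\[
\det W\geq\det(W-G_{b_0}+G_b)\geq\tfrac12\det W\,\big(1+\tr(W^{-1}G_b)\big),
\]
that is $\tr(W^{-1}G_b)\leq1$. Moreover $W\leq Q^{-1}$. With \eqref{eq:see} and the Cauchy--Schwarz inequality, we see that on $\cF$ there is a family $\cB$ such that
\begin{equation}\label{eq:blocks}
\sum_{b\notin\cB}\sum_{i\in b}x_iW^{-1}x_i^*\leq2s,\qquad(W^{-1})_{jj}\geq e^{2\ell}\ \text{ and }\ x_jW^{-1}x_j^*\geq1\ \text{ for }j\in S'.
\end{equation}

Now fix one of the at most $16^s$ families $\cB$ and condition on its rows. We may assume that the bound on $(W^{-1})_{jj}$ holds. For a row $x$ independent of $W$, write $\dE[xW^{-1}x^*\wedge1]=\theta s/n$. By lemma \ref{le:anti} and \eqref{eq:sym},
\[
\theta\geq c\min(n/s,K/2)\geq c\min(1/\rho,K/2),
\]
with an absolute constant $c$. We choose $K$ and $1/\rho$ so large that this implies $\theta\geq1$ and $16e^2\theta e^{-\theta/8}\leq e^{-2}$.

The sum in \eqref{eq:blocks} involves at least $n/4$ rows, and $\dE e^{-Y}\leq1-\dE Y/2$ for $0\leq Y\leq1$. So this sum is at most $2s$ with probability at most $e^{2s-\theta s/8}$. Independently, the conditions on the rows in $S'$ hold with probability at most $(\theta s/n)^{|S'|}$. Hence $\dP(\cF)\leq e^{-2s+o(s)}(s/n)^s$.

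\emph{Case (b).} Let $d=d(\underline\ell)$, let $w$ be a minimizer in $d(\bar\ell)$, and put $y_i=x_i-w(1,\ldots,1)$. Call the row $i$ \emph{null} if $\|y_i\|\leq\eta_0$. Then
\[
\dP(i\text{ is not null})\leq\dE\big[\|y_i/\eta_0\|^2\wedge1\big]\leq s(d+\kappa)/n\leq\rho(K+1).
\]
Call the row $i$ \emph{isolating} if, for some $j\in S'$, we have $|y_{ij}|\geq e^{-\ell/2}$ while the other coordinates of $y_i$ have total norm at most $\eta_0$. Splitting according to the size of $|\xi-w|$ gives
\[
d\leq n\dE\big[(e^{\underline\ell}|\xi-w|)^2\wedge1\big]\leq n\dP(|\xi-w|\geq e^{-\ell/2})+e^{-\ell/2}d(\bar\ell).
\]
So a row is isolating with probability at least $(1-\rho(K+1))(d-o(1))|S'|/n$.

Suppose that $\cF$ holds and that some row outside $S$ is null. By \eqref{eq:see}, each of the vectors $v$ above satisfies $|w\sum_lv_l|\leq2$. Hence $|y_iv|\leq3$ for $i\notin S$, and $|y_jv|\geq2$. The second bound shows that no row in $S'$ is null. The first shows that no row outside $S$ is isolating, since such a row would give $|y_iv|\geq e^{\ell/2}-1$ for the vector $v$ attached to its large coordinate. By the independence of the rows,
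\[
\dP(\cF)\leq(\rho(K+1))^{n/2}+\Big(\frac{s(d+\kappa)}n\Big)^{|S'|}\exp\Big(-(1-\rho)(1-\rho(K+1))ds+o(s)\Big).
\]
For small $\rho$, the first term is at most $e^{-n/2}\leq(s/(en))^se^{-s}$. If $\rho K(K+2)\leq\kappa$, the second is at most
\[
(s/n)^s\exp\big(s(\ln d-d+2\kappa+o(1))\big).
\]
Since $d\geq d_*$, we have $\ln d-d+2\kappa\leq-1-c_*/2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of proposition \ref{pr:loc}]
Suppose that $\cE_0$ holds and that $N(M_{\bullet S_0},\eta_0)\geq k/2$ for some $S_0$ with $|S_0|\leq\rho n$. Set $\eta_t=e^{2\ell t}\eta_0$ and, for $0\leq t<R$,
\[
S_{t+1}=\{j\in S_t:Q(M_{\bullet S_t},\eta_t)_{jj}>e^{2\ell}\}.
\]
By lemma \ref{le:remove}, $N(M_{\bullet S_t},\eta_t)\geq k/2-2rt\geq k/4$ for all $t\leq R$. In particular $|S_R|\geq k/4=ne^{-\e_TR}$, so there is $t<R$ with $|S_{t+1}|\geq(1-\e_T)|S_t|$. Since $\eta_0\leq\eta_t$, the event $\cF(S_t,S_{t+1})$ holds. Let $s=|S_t|\geq k/4$.

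For a given $s$, there are at most $(en/s)^se^{o(s)}$ possible pairs $(S_t,S_{t+1})$. By lemma \ref{le:pair}, the case $s\geq\ln T$ thus has probability at most $T^{-c}$.

The case $s<\ln T$ can occur only if $k<4\ln T$. Then $n\leq T^2$ and $r=0$, so that $\|M\|\leq\Theta$. The square matrix $M_{S_tS_t}$ has a singular value at most $\eta_R=e^{-R\ell}$. Hence $|\det M_{S_tS_t}|^{1/s}\leq\Theta e^{-R\ell/\ln T}\leq e^{-\ell}$. By \eqref{eq:det} and a union bound over the sets of size less than $\ln T$, this has probability at most $Ce^{2\ln^2T-\ell}\leq T^{-1}$.
\end{proof}

The proposition also applies to $M^*$. Let $\cE$ be the event that $\cE_0$ holds and that the conclusion of the proposition holds for both $M$ and $M^*$. Then $\dP(\cE^c)\leq T^{-c}$.

\begin{cor}\label{co:spread}
Suppose that $\cE$ holds, and let $B$ consist of some of the columns of $M$ or of $M^*$. If $N(B,\eta)\geq3k/4$, $\Gamma\geq1$ and $\eta\Gamma\leq\exp(-2T^{\gamma_1})$, then more than $\rho n$ diagonal entries of $Q(B,\eta)$ exceed $\Gamma^2$.
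\end{cor}

\begin{proof}
Let $S'$ be the set of these entries. By lemma \ref{le:remove}, $N(B_{\bullet S'},\exp(-T^{\gamma_1}))\geq3k/4-2r\geq k/2$. Hence $|S'|>\rho n$.
\end{proof}

\subsection{Distance from a heavy row to a vector space}

From now on we set
\[
L=T^\gamma,\qquad\eta=e^{-L},\qquad D=\lceil\sqrt{\ln T}\,\rceil,\qquad I_0=\{1,\ldots,\lfloor\rho n/2\rfloor\}.
\]
We generate $A_{ij}$ by drawing two independent copies $\xi^1_{ij},\xi^2_{ij}$ of $\xi$ and selecting one of them with a fair coin. Let $\theta_{ij}=(e^{L/8}|\xi^1_{ij}-\xi^2_{ij}|)^2\wedge1$. A row $i\in I_0$ is \emph{heavy} if
\[
\Delta_i:=\sum_{j\notin I_0}\theta_{ij}\geq D.
\]
Let $H$ be the set of heavy rows and $h=|H|$. Note that $H$ is independent of the columns in $I_0$.

\begin{lem}[Heavy rows]\label{le:heavy}
Fix $\delta>0$. Outside an event of probability at most $C(\ln T)^{-1/4}$, the following hold:
\begin{enumerate}
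\item[(i)] $h\geq nL^{-1/4}$;
\item[(ii)] if $\cE$ holds and $N(M,\eta)\geq k$, then the set $H_1=\{i\in H:Q(M^*,\eta)_{ii}>e^{L/2}\}$ has at most $\delta h$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that a row in $I_0$ is heavy with probability at least $(8D)^{-D}\geq L^{-1/8}$. If $\dE\Delta_i\geq2D$, this follows from Chebyshev's inequality, as $\operatorname{Var}\Delta_i\leq\dE\Delta_i$. Otherwise $n\dE\theta_{ij}\leq4D$. By \eqref{eq:sym} and lemma \ref{le:super},
\[
d_*\leq n\dP(\theta_{ij}=1)+4De^{2\ell_*-L/4},
\]
so that $\dP(\theta_{ij}=1)\geq1/n$. Take $D$ disjoint groups of at least $n/(4D)$ columns outside $I_0$. Each contains an index $j$ with $\theta_{ij}=1$ with probability at least $1/(8D)$, which proves the claim. Since $h$ is binomial, we get $h\geq\dE h/2\geq nL^{-1/4}$ with probability at least $1-T^{-1/2}$.

Let $Q^i=Q(B,\eta)$, where $B$ is $M$ with its $i$-th row deleted. Then $Q^i\geq Q(M,\eta)$, and Schur's formula gives
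\begin{equation}\label{eq:schur}
Q(M^*,\eta)_{ii}=\frac{\eta^{-2}}{1+M_{i\bullet}Q^iM_{i\bullet}^*}.
\end{equation}
Let $J_i=\{j\notin I_0:Q^i_{jj}\geq e^{7L/4}\}$. Call $i\in H$ \emph{exceptional} if $|J_i|\geq\rho n/2$ and $M_{i\bullet}Q^iM_{i\bullet}^*\leq e^{3L/2}$. Under the assumption of (ii), corollary \ref{co:spread} with $\Gamma=e^{7L/8}$ gives $|J_i|\geq\rho n/2$ for all $i$. By \eqref{eq:schur}, every element of $H_1$ is then exceptional.

Condition on $z$, on the rows other than $i$, and on the multiset $\{\theta_{ij}\}_{j\notin I_0}$. Suppose that $i$ is heavy and $|J_i|\geq\rho n/2$. The sum $\Delta'=\sum_{j\in J_i}\theta_{ij}$ is obtained by sampling without replacement. Its mean is at least $\rho D/2$ and its variance is at most its mean. Hence $\Delta'\geq\rho D/4$ except with probability $C/D$.

Next condition on all the pairs $(\xi^1_{ij},\xi^2_{ij})$ of the row $i$. Lemma \ref{le:anti} applies to $e^{-3L/4}(Q^i)^{1/2}M_{i\bullet}^*$, as a function of the coins, with $\Sigma\geq\Delta'/2$. So a heavy row is exceptional with conditional probability at most $CD^{-1/2}$, and the mean number of exceptional rows is at most $CD^{-1/2}\dE h$. By Markov's inequality, this number exceeds $\delta\,\dE h/2$ with probability at most $CD^{-1/2}$.
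\end{proof}

\subsection{Addition of columns}

Let $\eta_\star=e^{-L/2}$. We call a positive matrix \emph{spread} if more than $\rho n$ of its diagonal entries exceed $e^{L/2}$.

\begin{lem}[Addition of columns]\label{le:add}
There is a constant $\delta>0$ such that the following event has probability at most $CL^{-1/2}$: we have $h\geq nL^{-1/4}$ and, for some $H'\subset H$ with $|H'|\leq\delta h$, the matrix $(M_{I\bullet}M_{I\bullet}^*+\eta_\star^2)^{-1}$ with $I=H^c\cup H'$ is spread.
\end{lem}

\begin{proof}
By lemma \ref{le:tail} and \eqref{eq:det}, except with probability $CL^{-1/2}$,
\begin{equation}\label{eq:budget}
\ln\det(MM^*+1)\leq n\sqrt L\quad\text{and}\quad\ln|\det M_{H^cH^c}|\geq-n\sqrt L.
\end{equation}
Condition on $z$, on $H$ and on the columns outside $H$. The columns of $A$ in $H$ still have i.i.d.\ entries of law $\xi$. Fix $H'$. Start from $B_0=M_{IH^c}$ and append one by one the columns $y_1,\ldots,y_h$ of $M_{IH}$. This gives matrices $B_1,\ldots,B_h$, with $B_h=M_{I\bullet}$ up to the order of the columns. The matrices $Q_t=(B_tB_t^*+\eta_\star^2)^{-1}$ decrease with $t$, and $F_t=-\ln\det Q_t$ satisfies
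\[
F_t-F_{t-1}=\ln(1+y_t^*Q_{t-1}y_t).
\]

If $Q_{t-1}$ is spread, lemma \ref{le:anti} applies to $Y=e^{\ell_*-L/4}Q_{t-1}^{1/2}y_t$ with $\Sigma\geq\rho$. So $\dE[\|Y\|^2\wedge1]\geq2\beta$ for a constant $\beta>0$, and $\dP(\|Y\|^2\geq\beta)\geq\beta$. Therefore, given the past, with probability at least $\beta$ either $Q_{t-1}$ is not spread or $F_t-F_{t-1}\geq L/4$. If $Q_h$ is spread then so are all the $Q_t$. By Chernoff's bound, except with probability $e^{-\beta h/8}$,
\begin{equation}\label{eq:gain}
Q_h\text{ spread}\quad\Longrightarrow\quad F_h-F_0\geq\beta hL/8.
\end{equation}
Choose $\delta\leq\beta/16$ with $(e/\delta)^\delta\leq e^{\beta/16}$. By a union bound, \eqref{eq:gain} holds for all $H'$ at once, except with probability $e^{-\beta h/16}$. This is less than $L^{-1/2}$ when $h\geq nL^{-1/4}$.

On the other hand, $F_h\leq\ln\det(MM^*+1)$. Taking the Schur complement of the block $H^c$ in $B_0B_0^*+\eta_\star^2$ gives $F_0\geq2\ln|\det M_{H^cH^c}|-|H'|L$. Under \eqref{eq:budget} we thus have $F_h-F_0\leq3n\sqrt L+\beta hL/16$. If $h\geq nL^{-1/4}$, this is less than $\beta hL/8$, so $Q_h$ is not spread.
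\end{proof}

\subsection{Proof of theorem \ref{th:small}}

Take $\delta$ as in lemma \ref{le:add}. Suppose that $\cE$ and the conclusions of lemma \ref{le:heavy} hold, and that $s_{n-k+1}(M)\leq\eta$. Then $N(M^*,\eta)=N(M,\eta)\geq k$, and $|H_1|\leq\delta h$. Let $I=H^c\cup H_1$. Lemma \ref{le:remove} with $B=M^*$ and $\Gamma=e^{L/4}$ gives
\[
N((M^*)_{\bullet I},\eta_\star)\geq k-2r\geq3k/4.
\]
By corollary \ref{co:spread} with $\Gamma=e^{L/4}$, the matrix $Q((M^*)_{\bullet I},\eta_\star)=(M_{I\bullet}M_{I\bullet}^*+\eta_\star^2)^{-1}$ is spread. So the event of lemma \ref{le:add} occurs. The probability to be bounded is therefore at most $T^{-c}+C(\ln T)^{-1/4}+CL^{-1/2}$. \qed

\section{Convergence of the spectral measure}\label{se:ev}

Throughout this section we assume (L1--L2).

\subsection{Uniform integrability}\label{ss:ui}

In this paragraph $(\sigma,\Pi)$ is supercritical and $z$ is uniform on $\Omega$. Fix $1/p<\gamma<\gamma'<1$ and $1<q<1/\gamma'$. We claim that
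\begin{equation}\label{eq:ui}
\int|\ln s|^q\,\nu_{A-z}(ds)\quad\text{is bounded in probability.}
\end{equation}
Lemma \ref{le:tail} handles the range $s\geq1$. For the rest, let $n>T_0\geq4$, and define $T_j=T_{j-1}^{\gamma'/\gamma}$ and $k_j=\lceil n/T_j\rceil$. Let $J$ be the first index with $T_J\geq n$, so that $k_J=1$. For $1\leq j\leq J$ we have $k_j\leq k_{j-1}\leq2n/T_{j-1}$. By theorem \ref{th:small}, outside an event of probability at most
\[
C\sum_{j\geq0}(\ln(T_j/2))^{-1/4}\leq C(\ln T_0)^{-1/4},
\]
we have $-\ln s_{n-k_j+1}(A-z)\leq T_j^\gamma=T_{j-1}^{\gamma'}$ for all $1\leq j\leq J$. By monotonicity,
\[
-\ln s_{n-i+1}(A-z)\leq\max(2n/i,T_0)^{\gamma'}\quad\text{for all }1\leq i\leq n.
\]
Since $q\gamma'<1$ and $T_0$ is arbitrary, \eqref{eq:ui} follows.

By theorem \ref{th:sv} and Fatou's lemma, $|\ln s|^q$ is $\nu_{\sigma,\Pi,z}$-integrable for a.e.\ $z$. Let $U(z)$ be the right hand side of \eqref{eq:brown}. Truncating the logarithm and using \eqref{eq:ui}, we get $U_{\mu_A}(z)-U(z)\to0$ in probability, jointly in $A$ and $z$. This holds for every $\omega$. Lemmas \ref{le:tail} and \ref{le:herm} now show that $\mu_A$ converges in probability to the measure with potential $U$. This measure is isotropic because $U$ is radial.

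\subsection{Subcritical and critical cases}\label{ss:sub}

Suppose now that $\sigma=0$ and $d:=\Pi((0,\infty))\leq1$. We show that $\mu_A\weak\delta_0$ in probability, by conjugating $A$ to a small matrix. Choose $\e_n\to0$ so slowly that
\[
n\dP(|\zeta|>\e_n)\to d\quad\text{and}\quad n\dE[|\zeta|^2;|\zeta|\leq\e_n]\to0.
\]
Draw an edge $i\to j$ when $|A_{ij}-m_n|>\e_n$. Fix an integer $R$ and numbers $u,K\geq1$. Let $g(i)$ be the largest length, not exceeding $R$, of a directed walk starting at $i$. Then $\dP(g(1)=R)$ tends to the probability $\pi_R$ that a Poisson$(d)$ branching process reaches generation $R$. Since $d\leq1$, we have $\pi_R\to0$ as $R\to\infty$.

Let $\Lambda=\operatorname{diag}(u^{g(i)})$. Passing to $\Lambda^{-1}A\Lambda$ multiplies the entry $(i,j)$ by $u^{g(j)-g(i)}\leq u^R$. If $i\to j$, this factor is at most $1$, and it is at most $1/u$ when $g(i)<R$. Write $\Lambda^{-1}A\Lambda=B_1+B_2+B_3$, where the three terms come from $\zeta\ind_{|\zeta|>\e_n}$, $\zeta\ind_{|\zeta|\leq\e_n}$ and $m_n$. Set $\Phi(B)=\int\ln(1+s)\,\nu_B(ds)$. By lemma \ref{le:basic}(ii)--(iii),
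\[
\int\ln(1+|w|)\,\mu_A(dw)\leq\frac1n\sum_{i,j}\ln(1+|(B_1)_{ij}|)+\Phi(B_2)+\Phi(B_3).
\]
Here $\Phi(B_2)\leq\|B_2\|_\HS/\sqrt n$ tends to $0$ in mean, and $\Phi(B_3)\leq\ln(1+u^Rn)/n$. The out-degrees are bounded in $L^2$. Separating the entries with $|\zeta|>K$ and using the Cauchy--Schwarz inequality, we find
\[
\varlimsup_{n\to\infty}\dE\int\ln(1+|w|)\,\mu_A(dw)\leq\frac Ku+CK\sqrt{\pi_R}+\sup_nn\dE[\ln(1+|\zeta|);|\zeta|>K].
\]
Let $u,R\to\infty$ and then $K\to\infty$. By (L2), the right hand side tends to $0$.

\subsection{Invertibility}

For the almost sure statement we need a bound on $s_n(A-z)$ whose failure probability is summable. We denote by $|Z|$ the uniform probability of a set $Z\subset\Omega$.

\begin{prop}[Invertibility]\label{pr:inv}
Assume (L3). There is $b>0$ such that a.s., for all large $n$, we have $\|A\|\leq n^b$ and the set $Z=\{z\in\Omega:s_n(A-z)\leq n^{-b}\}$ satisfies $|Z|\leq n^{-1/20}$.
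\end{prop}

\begin{proof}
Let $s=\lfloor n/\ln^2n\rfloor$. Let $\cG$ be the event that $\|A\|\leq n^{b_1}$ and that, for $B\in\{A,A^*\}$,
\[
\|B_{S^cS}v\|\geq n^{-b_1}\|v\|\quad\text{for all }|S|\leq s\text{ and }v\in\dC^S.
\]
By (L3), $\|A\|$ is at most a fixed power of $n$, except with probability $n^{-2}$. Also $\dP(|\xi-w|<n^{-1/\tau}/2)\leq\sqrt{1-\tau}$ for every $w$. A fixed unit vector $v$ has a coordinate of modulus at least $n^{-1/2}$. So $\|B_{S^cS}v\|<n^{-1/\tau-1/2}/2$ has probability at most $(1-\tau)^{n/4}$. The sets $S$, together with nets of polynomial precision in their unit spheres, give $e^{O(s\ln n)}=e^{o(n)}$ vectors. Hence $\dP(\cG^c)\leq2n^{-2}$ if $b_1$ is large.

Set $b_2=6b_1+6$, take $b>2b_2+1/\tau$, and let $\e=n^{b_2-b}$. On $\cG$, for $B\in\{A,A^*\}$, $|S|\leq s$ and $v\in\dC^n$,
\begin{equation}\label{eq:sparse}
\max\big(\|v_{S^c}\|,\|(Bv)_{S^c}\|\big)\leq n^{1-b_2}\quad\Longrightarrow\quad\|v\|\leq3n^{-4b_1-5}.
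\end{equation}

\emph{Reduction to one row.} Choose measurably a unit vector $v^i(z)$ annihilated by all the rows of $A-z$ except the $i$-th, and depending only on these rows. Let $Z_i=\{z\in\Omega:\|(A-z)v^i(z)\|\leq\e\}$. Suppose that $\cG$ holds and $z\in Z$. Take a unit vector $u$ with $\|(A-z)^*u\|\leq n^{-b}$. By \eqref{eq:sparse}, more than $s$ indices $i$ satisfy $|u_i|\geq n^{-b_2}$. For each of them $z\in Z_i$, because
\[
|u_i|\,\|(A-z)v^i(z)\|=|u^*(A-z)v^i(z)|\leq n^{-b}.
\]
Thus $|Z|\leq s^{-1}\sum_i|Z_i|$ on $\cG$. If $z_1,\ldots,z_5$ are independent and uniform on $\Omega$, Jensen's inequality gives
\begin{equation}\label{eq:five}
\dE[|Z|^5;\cG]\leq(n/s)^5\max_i\dP(\cG,\ z_1,\ldots,z_5\in Z_i).
\end{equation}

\emph{Five shifts.} Fix $i$. Except with probability $Cn^{-2}$, the points $z_a$ are at mutual distance at least $1/n$, and we assume this. Let $V$ be the $n\times5$ matrix with columns $v_a=v^i(z_a)$, and let $\Lambda=\operatorname{diag}(z_a)$. On the event in \eqref{eq:five} we have $\|AV-V\Lambda\|\leq3\e$. We claim that on this event, for every space $F$ of row vectors with $\dim F\leq2$, more than $s$ rows of $V$ are at distance at least $n^{-b_2}$ from $F$.

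Suppose that the set $S$ of these rows has at most $s$ elements. Choose a unit vector $x\in\dC^5$ with $\phi x=\phi\Lambda x=0$ for all $\phi\in F$. This amounts to at most four linear conditions. The vector $v=Vx$ then satisfies the assumption of \eqref{eq:sparse} with $B=A$. Take $a$ with $|x_a|\geq5^{-1/2}$, and let $P(w)=\prod_{a'\neq a}(w-z_{a'})$. Then
\[
\|P(A)v\|\geq|x_aP(z_a)|-Cn^{3b_1}\e\geq n^{-4}/3.
\]
But \eqref{eq:sparse} gives $\|P(A)v\|\leq16n^{4b_1}\|v\|\leq48n^{-5}$. This contradiction proves the claim.

By the claim, we can select greedily $\lfloor s/3\rfloor$ disjoint triples of rows of $V$ such that, in each triple, every row is at distance at least $n^{-b_2}$ from the span of the preceding ones. The existence of such triples depends only on $V$, which is independent of $A_{i\bullet}$. Given such a $V$, lemma \ref{le:halasz} shows that $\|A_{i\bullet}V-V_{i\bullet}\Lambda\|\leq3\e$ has probability at most $Cs^{-3/2}$. By \eqref{eq:five} and Markov's inequality,
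\[
\dP(\cG,\ |Z|>n^{-1/20})\leq n^{1/4}\,n^{-3/2+o(1)}.
\]
This is summable, and the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Proof of theorem \ref{th:main}}

Convergence in probability to $\mu=\mu_{\sigma,\Pi}$ was obtained in paragraphs \ref{ss:ui} and \ref{ss:sub}. Assume now (L3). Let $f_n(s)$ be $\ln s$ truncated to the interval $[-2b\ln n,2b\ln n]$, and put $V_n(z)=\int f_n\,d\nu_{A-z}$. By lemma \ref{le:conc},
\[
\dE|V_n(z)-\dE V_n(z)|^4\leq Cn^{-2}\ln^4n,
\]
so a.s.\ $V_n-\dE V_n\to0$ in $L^4(\Omega)$. By proposition \ref{pr:inv}, a.s.\ for large $n$ we have $V_n=U_{\mu_A}$ on $\Omega\setminus Z$. Hence a.s.\ $U_{\mu_A}-\dE V_n\to0$ in measure on $\Omega$. By lemmas \ref{le:tail} and \ref{le:herm}, $\dist(U_{\mu_A},U_\mu)\to0$ in probability. So the deterministic functions $\dE V_n$ tend to $U_\mu$ in measure on $\Omega$, and therefore a.s.\ $U_{\mu_A}$ does too. This holds for every integer $\omega\geq2$.

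Finally let $1<q<p$, and apply lemma \ref{le:conc} to $(\ln_+s\wedge b\ln n)^q$. Together with lemma \ref{le:tail} and the bound $\|A\|\leq n^b$, it shows that $\int(\ln_+s)^q\,d\nu_A$ is a.s.\ bounded. By lemma \ref{le:basic}(ii), so is $\int(\ln_+|w|)^q\,d\mu_A$. Lemma \ref{le:herm} gives the almost sure convergence. \qed

\subsection{Proof of theorem \ref{th:stable}}

In both cases $a_n=n^{1/\alpha+o(1)}$ and $\dE|X_{11}|^r<\infty$ for $0<r<\alpha$, with $\alpha=2$ in (ii). Since $X_{11}$ is not constant, (L3) holds. We use Karamata's theorem on truncated moments \cite[VIII.9]{Feller}.

In case (i) take $\zeta=X_{11}/a_n$. For $x>0$,
\[
n\dP(|\zeta|>x)\to x^{-\alpha},\qquad n\dE[|\zeta|^2;|\zeta|\leq x]\to\frac{\alpha}{2-\alpha}x^{2-\alpha},
\]
and $n\dE[|\zeta|^r;|\zeta|>1]$ is bounded for $0<r<\alpha$. For $\alpha/2<r<\min(\alpha,1)$ we also have $\sqrt n\,\dE[|\zeta|;|\zeta|\leq1]\leq\sqrt n\,\dE|\zeta|^r\to0$. So (L1--L2) hold with $\sigma=0$ and $\Pi(dx)=\alpha x^{-1-\alpha}dx$.

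In case (ii) take $m_n=m/a_n$ and $\zeta=(X_{11}-m)/a_n$. For $x>0$ we have $n\dE[|\zeta|^2;|\zeta|\leq x]\to1$ and $n\dE[|\zeta|;|\zeta|>x]\to0$. Since $\dE\zeta=0$, (L1--L2) hold with $\sigma=1$ and $\Pi=0$.

By theorem \ref{th:main}, $\mu_{X/a_n}$ converges a.s.\ to a limit which depends only on $\alpha$. It is enough to identify this limit on one example. In (i) we take a law satisfying (H1--H3) and apply \cite[Theorem 1.2]{BCC}. In (ii) we take Gaussian entries and apply the circular law. \qed

\appendix

\section{Logarithmic potentials and Hermitization}

For measurable functions on $\dC$, set $\dist(U,V)=\int(|U-V|\wedge1)\,e^{-|z|^2}dz$. This distance describes local convergence in measure. The following is a standard form of Girko's method, see \cite{BC}.

\begin{lem}[Hermitization]\label{le:herm}
Let $q>1$, and let $\mu_n$ be random probability measures on $\dC$ such that $\int(\ln_+|w|)^q\,d\mu_n$ is bounded in probability. Then $\mu_n$ converges in probability to a deterministic measure $\mu$ if and only if $\dist(U_{\mu_n},U)\to0$ in probability for a deterministic function $U$. In this case $U=U_\mu$ a.e. The same is true with ``a.s.'' in place of ``in probability'' throughout.
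\end{lem}

\begin{proof}
The set $\mathcal P_K$ of probability measures with $\int(\ln_+|w|)^q\,d\mu\leq K$ is compact. The map $w\mapsto\ln|\cdot-w|$ is continuous from $\dC$ to $L^1(e^{-|z|^2}dz)$. Its norm is $O(1+\ln_+|w|)$, which is uniformly integrable over $\mathcal P_K$. So $\mu\mapsto U_\mu$ is continuous on $\mathcal P_K$. It is injective because $\Delta U_\mu=2\pi\mu$. Hence it is a homeomorphism from $\mathcal P_K$ onto a compact set for $\dist$. The lemma follows by taking $K$ large.
\end{proof}

\section{General spectral estimates}

\begin{lem}[Classical inequalities \cite{Bhatia}]\label{le:basic}
Let $B,B'$ be $n\times n$ complex matrices.
\begin{enumerate}
\item[(i)] (Weyl) If $i+j-1\leq n$, then $s_{i+j-1}(B+B')\leq s_i(B)+s_j(B')$. In particular, the distribution functions of $\nu_B$ and $\nu_{B'}$ differ by at most $\operatorname{rank}(B-B')/n$.
\item[(ii)] (Weyl) If $t\mapsto f(e^t)$ is convex and nondecreasing, then $\int f(|w|)\,d\mu_B\leq\int f\,d\nu_B$.
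\item[(iii)] (Rotfel'd) The function $B\mapsto\sum_i\ln(1+s_i(B))$ is subadditive. In particular, it is at most $\sum_{i,j}\ln(1+|B_{ij}|)$.
\end{enumerate}
\end{lem}

\begin{lem}[Concentration {\cite[Lemma C.2]{BCC}}]\label{le:conc}
If the $n\times n$ matrix $B$ has independent rows and $f:\dR_+\to\dR$ has total variation at most $1$, then for $t\geq0$,
\[
\dP\Big(\Big|\int f\,d\nu_B-\dE\int f\,d\nu_B\Big|\geq t\Big)\leq2e^{-2nt^2}.
\]
\end{lem}

\section{Additional lemmas}

We use two anti-concentration bounds, of the type due to Esseen \cite{Esseen} and Hal\'asz \cite{Halasz}. We include the proofs because the constants must not depend on the dimension. Let $Y_1,\ldots,Y_n$ be independent random vectors in $\dC^m$, with independent copies $Y_j'$. Let $Y=\sum_jY_j-w$, where $w\in\dC^m$ is deterministic.

\begin{lem}\label{le:anti}
Let $\Sigma=\sum_j\dE[\|Y_j-Y_j'\|^2\wedge1]$. With absolute constants,
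\[
\dP(\|Y\|\leq1)\leq C\Sigma^{-1/2}\quad\text{and}\quad\dE[\|Y\|^2\wedge1]\geq c(\Sigma\wedge1).
\]
\end{lem}

\begin{proof}
Let $g$ be a standard Gaussian vector in $\dC^m\simeq\dR^{2m}$, and let $\langle\cdot,\cdot\rangle$ be the real scalar product. Apply the inequality $x\leq e^{-(1-x^2)/2}$ to the modulus of the characteristic function of each $Y_j$. This gives
\begin{equation}\label{eq:fourier}
\dE e^{-\|Y\|^2/2}=\dE e^{i\langle g,Y\rangle}\leq\dE_g\exp\Big(-\frac12\sum_j\dE_Y\big[1-\cos\langle g,Y_j-Y_j'\rangle\big]\Big).
\end{equation}
The sum is $\Sigma$ times an average of $U_y=(1-\cos\langle g,y\rangle)/(\|y\|^2\wedge1)$ over $y\neq0$, for a probability measure which does not depend on $g$. By Jensen's inequality, \eqref{eq:fourier} is at most $\sup_y\dE e^{-\Sigma U_y/2}$.

If $G$ is a real Gaussian variable with any mean and with variance $t^2$, its density modulo $2\pi$ is at most $C/(t\wedge1)$. Hence
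\begin{equation}\label{eq:cos}
\dP\big(1-\cos G\leq u(t^2\wedge1)\big)\leq C\sqrt u,\qquad u>0.
\end{equation}
It follows that $\dE e^{-\|Y\|^2/2}$ is at most $C\Sigma^{-1/2}$, and also at most $1-c(\Sigma\wedge1)$. The first bound gives the first claim. The second gives the second claim, since $1-e^{-x/2}\leq x\wedge1$.
\end{proof}

\begin{lem}\label{le:halasz}
Let $Y_j=\xi_jy_j$, where the $y_j\in\dC^m$ are deterministic and the $\xi_j$ are i.i.d.\ with $\dP(|\xi_1-\xi_2|\geq a)\geq\tau$. Suppose that there are $N$ disjoint triples $(j_1,j_2,j_3)$ in which each $y_{j_l}$ is at distance at least $1/a$ from the complex span of the preceding vectors. Then $\dP(\|Y\|\leq1)\leq C(\tau N)^{-3/2}$.
\end{lem}

\begin{proof}
The sum in \eqref{eq:fourier} is at least $\tau N$ times an average of $\sum_{l=1}^3(1-\cos G_l)$, where $G_l=\langle g,x_ly_{j_l}\rangle$. The average is over the triples and over numbers $x_l$ with $|x_l|\geq a$. By Jensen's inequality, it suffices to bound $\dE\exp(-\frac{\tau N}2\sum_l(1-\cos G_l))$ for a fixed triple and fixed $x_l$. Given the preceding variables, $G_l$ is Gaussian with variance at least $1$. By \eqref{eq:cos}, each of the three factors contributes at most $C(\tau N)^{-1/2}$.
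\end{proof}

\begin{thebibliography}{99}
\bibitem{Bai} Z.~D. Bai, \emph{Circular law}, Ann. Probab. 25 (1997), 494--529.
\bibitem{BH} Z.~D. Bai and J. Hu, \emph{A revisit of the circular law}, arXiv:2408.13490.
\bibitem{Bhatia} R. Bhatia, \emph{Matrix analysis}, Springer, 1997.
\bibitem{BCC} C. Bordenave, P. Caputo and D. Chafa\"i, \emph{Spectrum of non-Hermitian heavy tailed random matrices}, Comm. Math. Phys. 307 (2011), 513--560; expanded version arXiv:1006.1713.
\bibitem{BC} C. Bordenave and D. Chafa\"i, \emph{Around the circular law}, Probab. Surv. 9 (2012), 1--89.
\bibitem{BHMZ} O. Bousquet, S. Hanneke, S. Moran and N. Zhivotovskiy, \emph{Proper learning, Helly number, and an optimal SVM bound}, Conference on Learning Theory, 2020.
\bibitem{CO} A. Campbell and S. O'Rourke, \emph{Spectrum of heavy-tailed elliptic random matrices}, Electron. J. Probab. 27 (2022), no. 125.
\bibitem{Esseen} C.-G. Esseen, \emph{On the concentration function of a sum of independent random variables}, Z. Wahrsch. Verw. Gebiete 9 (1968), 290--308.
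\bibitem{Feller} W. Feller, \emph{An introduction to probability theory and its applications, Vol. II}, 2nd ed., Wiley, 1971.
\bibitem{Girko} V.~L. Girko, \emph{The circular law}, Teor. Veroyatnost. i Primenen. 29 (1984), 669--679.
\bibitem{Halasz} G. Hal\'asz, \emph{Estimates for the concentration function of combinatorial number theory and probability}, Period. Math. Hungar. 8 (1977), 197--211.
\bibitem{HH} Y. He and J. Huang, \emph{The oriented Kesten--McKay law for random regular digraphs}, arXiv:2609.05297.
\bibitem{HL} J. Heiny and M. Louvaris, \emph{Spectrum of non-Hermitian self-normalized random matrices with heavy tails}, arXiv:2611.17064.
\bibitem{Jung} P. Jung, \emph{L\'evy--Khintchine random matrices and the Poisson weighted infinite skeleton tree}, arXiv:1402.1096.
\bibitem{RT} M. Rudelson and K. Tikhomirov, \emph{The sparse circular law under minimal assumptions}, Geom. Funct. Anal. 29 (2019), 561--637.
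\bibitem{RV} M. Rudelson and R. Vershynin, \emph{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. 218 (2008), 600--633.
\bibitem{SSS} A. Sah, J. Sahasrabudhe and M. Sawhney, \emph{The limiting spectral law for sparse iid matrices}, arXiv:2310.17635.
\bibitem{SSS2} A. Sah, J. Sahasrabudhe and M. Sawhney, \emph{The sparse circular law, revisited}, Bull. Lond. Math. Soc. 57 (2025).
\bibitem{TV} T. Tao and V. Vu, \emph{Random matrices: universality of ESDs and the circular law}, with an appendix by M. Krishnapur, Ann. Probab. 38 (2010), 2023--2065.
\bibitem{Zak} I. Zakharevich, \emph{A generalization of Wigner's law}, Comm. Math. Phys. 268 (2006), 403--414.
\end{thebibliography}

\end{document}
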